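\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\dd}{\boldsymbol{\delta}^2_1}
\newcommand{\DD}{\boldsymbol{\Delta}^2_1}
\newcommand{\pw}{\wp}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fA}{\mathfrak{A}}

\title{Supercompactness up to $\Theta$ in $L(\bR)$}
\author{Claude}
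\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assume $AD+V=L(\bR)$. We show that $\omega_2$, all the projective ordinals and $\dd$ are $\lambda$-supercompact for every $\lambda<\Theta$. In fact, an uncountable cardinal $\kappa\leq\dd$ is ${<}\Theta$-supercompact if and only if it is $\dd$-strongly compact, if and only if it is regular and is either a Suslin cardinal or the successor of one.
\end{abstract}

The supercompactness of $\omega_1$ under $AD$ goes back to Harrington--Kechris (\cite{HK}) and Becker (\cite{Becker1}). In $L(\bR)$ it extends to every $\lambda<\Theta$ by a theorem of Woodin, and Neeman (\cite{Neeman}) obtained the measures from iterable models and proved them unique. For larger cardinals the known supercompactness theorems stop at $\dd$. Becker (\cite{Becker2}) proved that $\omega_2$ is $\dd$-supercompact, Becker and Jackson (\cite{BJ}) took up the projective ordinals, and Jackson (\cite{JacksonSquare}) extended Becker's theorem to all regular cardinals that are Suslin or successors of Suslin cardinals. Sargsyan (\cite{Sargsyan}) derived Becker's theorem from the $\HOD$ analysis and showed that $\omega_2$ is ${<}\Theta$-strongly compact. His proof of normality rests on the $\Sigma^2_1$ basis theorem and does not apply past $\dd$.

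Here we remove the bound $\dd$. Every cardinal $\kappa\leq\dd$ covered by Jackson's theorem is ${<}\Theta$-supercompact, and no other uncountable $\kappa\leq\dd$ is even $\dd$-strongly compact (Theorem~\ref{main}). For $\omega_2$ this strengthens both results of \cite{Sargsyan}. For the larger cardinals, ${<}\Theta$-strong compactness also appears to be new.

The main case is $\kappa=\dd$. We reflect a counterexample to a level $M$ of $L(\bR)$, build a normal measure outside $M$ from scales, and then show that $M$ can define its part of that measure. Comparison of mice is what makes the last step possible. The proof thus combines the generic codes of Kechris and Woodin (\cite{KW}) with ranges of iteration maps, a connection that Sargsyan proposed in \cite{Sargsyan}. Jackson's theorem is used, not re-proved.

\section{Measures on $\pw_{\omega_1}(\eta)$}

We work in $ZF+AD+V=L(\bR)$. A \emph{measure} is a countably complete ultrafilter, possibly principal. If $\nu$ is a measure and $f$ is ordinal valued, $[f]_\nu$ is the ordinal that $f$ represents, and $j_\nu$ is the ultrapower map on the ordinals. A cardinal $\kappa$ is \emph{$\lambda$-strongly compact} if $\pw_\kappa(\lambda)$ carries a fine $\kappa$-complete ultrafilter, and \emph{$\lambda$-supercompact} if it carries a normal one. We count $\omega$ as a Suslin cardinal.

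We use the coding lemma, Wadge's lemma, the Kunen--Martin theorem and the following facts (see \cite{JacksonHandbook} and \cite{KoellnerWoodin} for the first four).
\begin{enumerate}
\item[(D1)] $DC$ holds, $\Theta$ is regular, and every set is ordinal definable from a real. Every set of reals has the Baire property, and wellordered unions of meager sets are meager.
\item[(D2)] $\boldsymbol{\Sigma}^2_1$ has the scale property and is the class of Suslin sets. The Suslin cardinals form a closed set whose largest element is the regular cardinal $\dd$.
\item[(D3)] (Ordinal determinacy.) If $\eta<\Theta$, $\pi:\eta^\omega\to\bR$ is continuous and $B\subseteq\bR$, then the game on $\eta$ with payoff $\pi^{-1}[B]$ is determined.
\item[(D4)] (Kunen.) Every countably complete filter on an ordinal below $\Theta$ extends to a measure.
\item[(J)] (Jackson, \cite{JacksonSquare}.) Every uncountable regular $\kappa\leq\dd$ that is a Suslin cardinal or the successor of one is $\dd$-supercompact.
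\end{enumerate}

We also use the Steel--Woodin analysis of $\HOD$ below $\Theta$ (\cite{SteelWoodin}; see also \cite{Trang}), relativized to a real $z$. As in \cite{Sargsyan}, our suitable premice have one Woodin cardinal. Let $\cF_z$ consist of the pairs $(\cP,A)$ such that $A$ is a finite set of $\OD_z$ sets of reals and $\cP$ is a countable, suitable, strongly $A$-iterable $z$-premouse. Put
\[ I(\cP,A)=\pi_{(\cP,A),\infty}[\gamma^{\cP}_A], \]
a countable subset of $\Theta$. By an \emph{iterate} we mean a non-dropping, correctly guided iterate. Thus the branches of short trees are given by $\mathcal Q$-structures, and a maximal tree is followed by the suitable premouse built over its common part. This notion does not mention $A$. The following is all that we need.
\begin{enumerate}
\item[(H1)] Let $(\cP,A)\in\cF_z$. If $\cR$ is an iterate of $\cP$, then $(\cR,A)\in\cF_z$ and $I(\cP,A)\subseteq I(\cR,A)$. Any finitely many premice occurring in $\cF_z$ have a common iterate.
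\item[(H2)] For each $A$, the union of the sets $I(\cP,A)$ is an ordinal $\gamma_{A,\infty}$. These ordinals are cofinal in $\Theta$.
\item[(H3)] If $(\cP,A)\in\cF_z$ and $B\subseteq A$, then $(\cP,B)\in\cF_z$ and $I(\cP,B)=I(\cP,A)\cap\gamma_{B,\infty}$.
\item[(H4)] If $\beta<\Theta$ and $F:\beta^k\to\beta$ is $\OD_z$, there is $\xi_F<\Theta$ such that every $I(\cP,A)$ containing $\xi_F$ is closed under $F$.
\end{enumerate}
In (H4), $\xi_F$ is the position of $(F,\beta)$ in the order of construction of the direct limit, which agrees with $\HOD_z$ below $\Theta$.

The rest of this section is a variant of the theory of \cite{KW}. Fix an infinite $\eta<\Theta$. An \emph{algebra} on $\eta$ is a function $G:\omega\times\eta^{<\omega}\to\eta$. A \emph{normed tree} on $\eta$ is a tree $T$ on $\omega\times\eta$, together with a map $y\mapsto|y|$ from $p[T]$ to $\eta$, such that
\begin{enumerate}
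\item $|y|\leq g(0)$ whenever $(y,g)\in[T]$,
\item for every $\xi<\eta$ there is $(y,g)\in[T]$ with $|y|=g(0)=\xi$.
\end{enumerate}
A set $Y\subseteq\eta$ is \emph{$\xi$-honest} if the $g$ in clause 2 can be found in $Y^\omega$. In particular $\xi\in Y$. We call $Y$ \emph{honest} if it is $\xi$-honest for all $\xi\in Y$.

An uncountable Suslin cardinal $\eta$ carries a normed tree such that
\begin{equation}\label{min}
|y|=\min\{g(0):(y,g)\in[T]\}.
\end{equation}
Indeed, let $T'$ be a tree on $\omega\times\eta$ whose projection is not $\beta$-Suslin for any $\beta<\eta$. The leftmost branches of the sections of $T'$ have $\eta$ many finite initial segments. Order these by length and then lexicographically, and let $(r_\xi:\xi<\eta)$ be the first $\eta$ of them. Let the branches of $T$ be the pairs $(n^\frown x,\xi^\frown g)$ with $(x,g)\in[T']$ and $g\res n=r_\xi$.

Now fix any normed tree $T$ on $\eta$. For countable $\sigma\subseteq\eta$ and $\xi\in\sigma$, put
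\[ e_\sigma(\xi)=\sup\{|y|:\exists g\in\sigma^\omega\ ((y,g)\in[T]\wedge g(0)=\xi)\}. \]
Then $e_\sigma(\xi)\leq\xi$, with equality if $\sigma$ is $\xi$-honest.

\begin{lemma}\label{game}
Let $\fA$ be a structure on $\eta$ in a countable relational language, and let $R\subseteq\eta\times\pw_{\omega_1}(\eta)\times\bR$. Suppose that every algebra on $\eta$ has a closed, honest, countable $\sigma$ such that $\forall\xi\in\sigma\,\exists y\,R(\xi,\sigma,y)$. Then there are an algebra $G$ and a continuous $\Psi:\eta^\omega\to\bR$ such that for every countable $G$-closed $\sigma$, honest or not,
\begin{enumerate}
\item $e_\sigma$ is an embedding of $\fA\res\sigma$ into $\fA$,
\item $R(e_\sigma(s(0)),e_\sigma[\sigma],\Psi(s))$ holds for every surjection $s:\omega\to\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let I and II alternately play the entries of $t\in\eta^\omega$, with II also playing the digits of a real $y$. Put $\sigma=\ran(t)$. Player II wins if clause 1 holds and $R(e_\sigma(t(0)),e_\sigma[\sigma],y)$.

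The tree $\{(u,v)\in(\omega\times\omega)^{<\omega}:(u,t\circ v)\in T\}$ determines $e_\sigma\circ t$. Hence the outcome depends only on this tree, the atomic type of $t$ in $\fA$, and $y$. These are coded by a real that depends continuously on the play, so the game is determined by (D3).

Given a strategy for I, choose $\sigma$ as in the hypothesis and closed under the strategy, whatever digits II plays. Let $\xi\in\sigma$ be the first move of I. Player II enumerates $\sigma$ and plays some $y$ with $R(\xi,\sigma,y)$. She wins, since $e_\sigma$ is the identity. So II has a winning strategy. Let $G$ give her ordinal moves, and let $\Psi(s)$ be her real when I plays $s$. If $s$ enumerates a $G$-closed $\sigma$, the resulting play has range $\sigma$.
\end{proof}

Put $C\in\mu_\eta$ if, for some algebra $G$, $C$ contains every honest $G$-closed member of $\pw_{\omega_1}(\eta)$. If $\tau$ is a countable elementary submodel of a sufficiently correct level of $L(\bR)$ and contains the normed tree, then $\tau\cap\eta$ is honest and closed under all algebras in $\tau$. So $\tau\cap\eta$ belongs to every member of $\mu_\eta\cap\tau$, and $\mu_\eta$ is a proper filter.

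\begin{corollary}\label{mu}
If for every algebra $G$ the set $C$ has an honest $G$-closed member, then $C\in\mu_\eta$. Moreover, $\mu_\eta$ is a normal fine measure on $\pw_{\omega_1}(\eta)$.
\end{corollary}

\begin{proof}
The first statement is Lemma~\ref{game} for the relation ``$\sigma\in C$''. It shows that $\mu_\eta$ is an ultrafilter. Fineness and countable completeness are clear. If $\tau$ as above contains a sequence of members of $\mu_\eta$, then $\tau\cap\eta$ lies in its diagonal intersection. As $\tau$ may also contain any given algebra, the diagonal intersection is in $\mu_\eta$.
\end{proof}

\section{Types of ordinals over countable hulls}

From here until Theorem~\ref{delta}, we assume towards a contradiction that $\dd$ is not ${<}\Theta$-supercompact. This assumption, (D1), (D2) and (H1)--(H4) for all $z$ hold in $L_\theta(\bR)$ for every sufficiently large regular $\theta$. Let $M=J_\gamma(\bR)$ be the least level of $L(\bR)$ that satisfies these statements together with $ZF^-+$``$\pw(\pw(\bR))$ exists''. This is the reflection of \cite[Section 7]{SteelWoodin}. By Steel's theorem on scales at the end of a weak gap (\cite{SteelScales}),
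\begin{center}
every set of reals in $M$ has a scale each of whose norms is in $M$.
\end{center}
Put $\kappa=(\dd)^M$ and $\rho=\Theta^M$, and fix $\lambda\in[\kappa,\rho)$ such that $M\vDash$ ``$\kappa$ is not $\lambda$-supercompact''. We call a set of ordinals \emph{small} if its cardinality is less than $\kappa$. Unless we say otherwise, we argue in $V$.

By the coding lemma, $M$ contains every bounded subset of $\rho$, and for $\beta<\rho$ it contains a surjection of $\bR$ onto $\pw(\beta)$. So $\kappa$ is a regular Suslin cardinal. Every set of reals in $M$ is $\rho$-Suslin. A set that is not Suslin in $M$ is not $\beta$-Suslin for any $\beta<\rho$. Hence $\rho$ is a Suslin cardinal of cofinality $\omega$, and $\rho\leq\dd$.

By (J), $\pw_\kappa(\rho)$ carries a fine $\kappa$-complete ultrafilter. It contains every nonempty family that is closed upwards under inclusion. Therefore
\begin{enumerate}
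\item[($*$)] any sequence of fewer than $\kappa$ nonempty, upwards closed subsets of $\pw_\kappa(\rho)$ has nonempty intersection.
\end{enumerate}

The next lemma is a local form of results of Kunen, Martin and Kechris (see \cite{KechrisMeasures}).

\begin{lemma}\label{few}
Let $0<\alpha<\kappa$. Every measure on $\alpha$ is in $M$. In $M$, these measures have a wellordering of length less than $\kappa$.
\end{lemma}

\begin{proof}
In $M$, fix a surjection $x\mapsto B_x$ of $\bR$ onto $\pw(\alpha)$ that is $\DD$ in the codes given by a $\DD$ norm of length $\alpha$. Let $z\mapsto r_z$ be a standard enumeration of the continuous functions on $\bR$, and put $a(z,p)=\{n:p\in B_{r_z(n^\frown z)}\}$. For each $z$, the set $\{a(z,p):p<\alpha\}$ is wellorderable and hence countable. By uniformization in $M$, there is a $(\DD)^M$ function $f:\bR\to\pw(\omega)$ with $f(z)\neq a(z,p)$ for all $z$ and $p$. Let $D=\{n^\frown z:n\in f(z)\}$.

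Let $\nu$ be a measure on $\alpha$, and put $\nu^*=\{x:B_x\in\nu\}$. If $D=r_z^{-1}[\nu^*]$, then countable completeness gives $p$ with $f(z)=a(z,p)$, which is impossible. So $\nu^*$ is Wadge reducible to $\bR\setminus D$, and $\nu\in M$.

For a Turing degree $d$, let $m_\nu(d)=\min\bigcap\{B_x:x\leq_T d\wedge B_x\in\nu\}$. Then $\nu$ is the image of the Martin measure under $m_\nu$. Comparing the functions $m_\nu$ on a cone therefore wellorders the measures. The induced prewellordering of the Wadge reductions is $(\DD)^M$, so its length is less than $\kappa$.
\end{proof}

Fix normed trees $T_\kappa$ and $T_\rho$ on $\kappa$ and $\rho$ that satisfy (\ref{min}), with norms $|\cdot|_\kappa$ and $|\cdot|_\rho$. Lemma~\ref{game} gives an algebra $G_\kappa$ on $\kappa$ and a generic coding function $W$:
\begin{center}
if $s$ enumerates an honest $G_\kappa$-closed subset of $\kappa$, then $|W(s)|_\kappa=s(0)$.
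\end{center}
Fix also a bijection of $\omega\times\kappa^{<\omega}$ with $\kappa$. An infinite $\alpha<\kappa$ is a \emph{closure point} if it is honest for $T_\kappa$ and $G_\kappa$-closed, and the bijection maps $\omega\times\alpha^{<\omega}$ onto $\alpha$. We identify these last two sets. The closure points are unbounded in $\kappa$. For a closure point $\alpha$, we define $\mu_\alpha$ using $T_\kappa\res\alpha$ and $|\cdot|_\kappa$.

Measures on ordinals below $\kappa$ are ordinal definable in $M$, each being determined by an ordinal in the Martin ultrapower. So by Lemma~\ref{few} we can fix in $M$ a list $(\nu_i:i<\kappa)$, without repetitions, of all measures on closure points. We call $i$ the \emph{index} of $\nu_i$. The measures on a given closure point have a small set of indices.

\begin{lemma}\label{bounds}
If $\beta<\rho$, then $\sup_{i<\kappa}j_{\nu_i}(\beta)<\rho$, and $j_{\mu_\alpha}(\beta)<\rho$ for every closure point $\alpha$. Hence, for each of these measures, every function into $\rho$ represents an ordinal below $\rho$.
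\end{lemma}

\begin{proof}
Each $j_{\nu_i}(\beta)$ is computed in $M$, where it is a surjective image of $\bR$. As $\rho$ is regular in $M$, the supremum is less than $\rho$.

Let $\pi:\bR\to\beta$ be a surjection in $M$, and let $F:\pw_{\omega_1}(\alpha)\to\beta$. Apply Lemma~\ref{game} to the relation ``$\pi(y)=F(\sigma)$''. For $\mu_\alpha$-almost every $\sigma$ we get $F(\sigma)=\pi(\Psi(s))$ for all $s$ enumerating $\sigma$. The function $\Psi$ is coded by a subset of $\alpha$. Also, $M$ correctly decides which of its sets are in $\mu_\alpha$, since it contains all algebras on $\alpha$. So $M$ has a surjection of $\pw(\alpha)$ onto $j_{\mu_\alpha}(\beta)$.

The last statement follows because $\rho$ has cofinality $\omega$.
\end{proof}

Fix $\lambda^*<\rho$ that is closed under G\"odel pairing and greater than every $j_{\nu_i}(\lambda)$.

Let $E\in M$ be a universal set for the coding lemma applied to $|\cdot|_\kappa$, and let $\alpha$ be a closure point. A real $x$ is an \emph{$\alpha$-code} for $f:\alpha\to\rho$ if, whenever $|w|_\kappa=p<\alpha$, the section $E_{x,w}$ is nonempty and consists of reals $y$ with $|y|_\rho=f(p)$. We then write $f_x=f$; the relevant $\alpha$ will be clear from the context. Every $f:\alpha\to\rho$ has an $\alpha$-code.

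As $E$ is $\rho$-Suslin, there is a tree $S$ on $\omega\times\omega\times\rho$ whose branches are the triples $(x,w,h)$ in which $h$ codes some $(y,g)\in[T_\rho]$ and a witness to $y\in E_{x,w}$, with $h(0)=g(0)$. Let $\ell(x,w)$ be the leftmost such $h$. By (\ref{min}),
\begin{equation}\label{value}
\text{if $x$ is an $\alpha$-code and $|w|_\kappa=p<\alpha$, then }f_x(p)=\ell(x,w)(0).
\end{equation}

Let $x$ be an $\alpha$-code. We attach to $x$ a function $N_x:\alpha\to\rho$ that records the generic values of $\ell(x,\cdot)$. For countable $\sigma\subseteq\alpha$, give $\sigma^\omega$ the product of the discrete topologies. Say that $r$ \emph{decides $(x,n)$ over $\sigma$ with value $\xi$} if $r\in\sigma^{<\omega}$ and $\ell(x,W(s))(n)=\xi$ for comeager many $s\in\sigma^\omega$ extending $r$.

Fix $n<\omega$ and $r\in\alpha^{<\omega}$. By (D1), for $\mu_\alpha$-almost every $\sigma$ some extension of $r$ decides $(x,n)$ over $\sigma$. By normality, a single extension does so for almost every $\sigma$. Let $d_x(n,r)$ be the least such extension, and let $v(\sigma)$ be the value it decides. Using a fixed injection of $\kappa^{<\omega}\times\rho$ into $\rho$, let $N_x(n,r)$ code the pair $(d_x(n,r),[v]_{\mu_\alpha})$. This is legitimate by Lemma~\ref{bounds}.

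For $\alpha$-codes $x$ and $x'$, let $D(x,x')$ be the set of honest $G_\kappa$-closed $\sigma\in\pw_{\omega_1}(\alpha)$ with the following property: whenever $r\in\sigma^{<\omega}$ and $N_x(n,r)=N_{x'}(n,r)$, the sequence $d_x(n,r)$ decides both $(x,n)$ and $(x',n)$ over $\sigma$, with the same value. By normality, $D(x,x')\in\mu_\alpha$.

Fix a level of $L(\bR)$ above $\Theta$ that is $\Sigma_n$-elementary in $L(\bR)$ for a sufficiently large $n$. A \emph{hull} is a countable elementary submodel $\tau$ of this level that contains the finitely many objects fixed in this section. We write $\sigma_\tau=\tau\cap\rho$. Given a closure point $\alpha\in\tau$ and $p<\alpha$, a measure $\nu\in\tau$ on $\alpha$ is the \emph{$\tau$-type} of $p$ if $p\in\bigcap(\nu\cap\tau)$. There is at most one such $\nu$. Two functions in $\tau$ that agree $\nu$-almost everywhere then agree at $p$.

Let $\sigma\subseteq\rho$ be countable, let $\nu$ be a measure on a closure point $\alpha$, and let $\zeta<\rho$. Write $\mathcal N$ for the set of measures on $\alpha$ with index in $\sigma$. An $\alpha$-code $x$ is \emph{$(\sigma,\nu,\zeta)$-tame} if there is $\iota:\mathcal N\to\sigma$ such that for every $m<\omega$ and every finite $\mathcal N_0\subseteq\mathcal N$, some $\alpha$-code $x'$ satisfies
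\[ x'\res m=x\res m,\qquad [f_{x'}]_\nu=\zeta,\qquad [N_{x'}]_{\nu'}=\iota(\nu')\ \text{ for all }\nu'\in\mathcal N_0. \]
In particular, if $[N_x]_{\nu'}\in\sigma$ for all $\nu'\in\mathcal N$, then $x$ is $(\sigma,\nu,[f_x]_\nu)$-tame.

The next proof follows the pattern of the usual arguments that propagate scales through measure and category quantifiers.

\begin{lemma}\label{special}
Let $\tau$ be a hull, $\alpha\in\tau$ a closure point, and $q:\pw_{\omega_1}(\rho)\to\alpha$ a function in $\tau$. Then $p=q(\sigma_\tau)$ has a $\tau$-type $\nu$. If $g:\alpha\to\rho$ is in $\tau$ and $x$ is $(\sigma_\tau,\nu,[g]_\nu)$-tame, then $f_x(p)\leq g(p)$.
\end{lemma}

\begin{proof}
Let $a$ be the set of all $q'(\sigma_\tau)$, where $q':\pw_{\omega_1}(\rho)\to\alpha$ is in $\tau$. As $\sigma_\tau\in\bigcap(\mu_\rho\cap\tau)$, the image of $\mu_\rho$ under $q'$ is the $\tau$-type of $q'(\sigma_\tau)$. So every member of $a$ has a $\tau$-type. Also, $a$ is countable and closed under every algebra on $\alpha$ that is in $\tau$.

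We claim that $a$ is honest for $T_\kappa$. Fix $q'\in\tau$ as above. Apply Lemma~\ref{game} on $\rho$ to the relation ``there is $h\in\alpha^\omega$ with $(y,h)\in[T_\kappa]$ and $|y|_\kappa=h(0)=q'(\sigma)$'', and take the resulting $G$ and $\Psi$ in $\tau$. Let $h_s$ be the leftmost $h\in\alpha^\omega$ with $(\Psi(s),h)\in[T_\kappa]$, if there is one. Whenever $s$ enumerates $\sigma_\tau$, we have $|\Psi(s)|_\kappa=h_s(0)=q'(\sigma_\tau)$.

For $r\in\rho^{<\omega}$ and $n<\omega$, let $q_{r,n}(\sigma)$ be the value that $h_s(n)$ takes for comeager many $s\in\sigma^\omega$ extending $r$. Let it be $0$ if $r\notin\sigma^{<\omega}$ or there is no such value. By (D1), for comeager many $s\in\sigma_\tau^\omega$, each $h_s(n)$ equals $q_{r,n}(\sigma_\tau)$ for some initial segment $r$ of $s$. Such an $r$ is in $\tau$, and so is $q_{r,n}$. Thus $h_s\in a^\omega$, which proves the claim. It follows that $a\in\bigcap(\mu_\alpha\cap\tau)$.

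Enumerate the measures on $\alpha$ in $\tau$ as $(\nu^k:k<\omega)$, and let $\iota$ witness that $x$ is tame. By elementarity there are $\alpha$-codes $x_m\in\tau$ such that
\[ x_m\res m=x\res m,\qquad [f_{x_m}]_\nu=[g]_\nu,\qquad [N_{x_m}]_{\nu^k}=\iota(\nu^k)\ \text{ for }k\leq m. \]
Then $f_{x_m}(p)=g(p)$ for all $m$.

Let $n<\omega$ and $r\in a^{<\omega}$. The ordinal identified with $(n,r)$ is in $a$, so it has a $\tau$-type $\nu^k$. Hence $N_{x_m}(n,r)=N_{x_k}(n,r)$ for all $m\geq k$. Since $a\in D(x_k,x_m)$, the extension $d_{x_k}(n,r)$ of $r$ decides every $(x_m,n)$ with $m\geq k$ over $a$, always with the same value. As $n$ and $r$ were arbitrary, for comeager many $s\in a^\omega$ each coordinate of $\ell(x_m,W(s))$ is eventually constant in $m$.

Choose such an $s$ that enumerates $a$ and has $s(0)=p$, and let $h$ be the limit of the $\ell(x_m,W(s))$. Then $|W(s)|_\kappa=p$, and $(x,W(s),h)\in[S]$ because $[S]$ is closed. By (\ref{value}), $f_x(p)\leq h(0)=g(p)$.
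\end{proof}

A least counterexample argument now removes the restriction on $p$.

\begin{proposition}\label{types}
Let $\tau$ be a hull and $\alpha\in\tau$ a closure point. Every $p<\alpha$ has a $\tau$-type $\nu$. If $g:\alpha\to\rho$ is in $\tau$ and $x$ is $(\sigma_\tau,\nu,[g]_\nu)$-tame, then $f_x(p)\leq g(p)$.
\end{proposition}

\begin{proof}
Fix $g\in\tau$. Call $p<\alpha$ \emph{good for} $\sigma\in\pw_{\omega_1}(\rho)$ if there is a measure $\nu$ on $\alpha$, with index in $\sigma$, such that
\begin{enumerate}
\item $f_x(p)=0$ for every $(\sigma,\nu,0)$-tame $x$,
\item $f_x(p)\leq g(p)$ for every $(\sigma,\nu,[g]_\nu)$-tame $x$.
\end{enumerate}
Let $q(\sigma)$ be the least $p$ that is not good for $\sigma$, or $0$ if there is none. Then $q\in\tau$. Lemma~\ref{special}, applied to the zero function and to $g$, shows that $q(\sigma_\tau)$ is good for $\sigma_\tau$. So every $p<\alpha$ is good for $\sigma_\tau$.

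Let $\nu$ witness this for $p$. If $B\in\nu\cap\tau$, the characteristic function of $\alpha\setminus B$ has a code in $\tau$, and this code is $(\sigma_\tau,\nu,0)$-tame. By clause 1, $p\in B$. Thus $\nu$ is the $\tau$-type of $p$, and clause 2 finishes the proof.
\end{proof}

\section{A measure on $\pw_\kappa(\lambda)$}

For a hull $\tau$, put
\[ X(\tau)=\bigcup\big(\tau\cap\pw_\kappa(\lambda)\big)\in\pw_\kappa(\lambda). \]
Our first task is to recognize sets of this form. In this section honesty refers to $T_\rho$. A small $Y\subseteq\rho$ is \emph{full} if it has the following three properties.
\begin{enumerate}
\item[(F1)] $Y$ is $\xi$-honest for every $\xi\in Y\cap\lambda^*$.
\item[(F2)] If $\alpha\in Y$ is a closure point and $\nu$ is a measure on $\alpha$, then the index of $\nu$ is in $Y$. Moreover, for every $\zeta\in Y\cap j_\nu(\lambda)$ there is an $\alpha$-code $x$ such that
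\begin{equation}\label{rep}
\begin{gathered}
\ran(f_x)\subseteq Y\cap\lambda,\qquad [f_x]_\nu=\zeta,\\
Y\text{ is $[N_x]_{\nu'}$-honest for every measure $\nu'$ on }\alpha.
\end{gathered}
\end{equation}
\item[(F3)] $Y\cap\lambda=\bigcup_{n<\omega}\ran(g_n)$ for some functions $g_n:\alpha_n\to\lambda$, where each $\alpha_n\in Y$ is a closure point and $[g_n]_\nu\in Y$ for every measure $\nu$ on $\alpha_n$.
\end{enumerate}
A full set need not be honest. A family $\cT$ of hulls is \emph{large} if $\{\sigma_\tau:\tau\in\cT\}\in\mu_\rho$. By Corollary~\ref{mu}, the hulls containing any given $b\in\pw_\kappa(\lambda)$ form a large family.

\begin{lemma}\label{recognition}
Let $\cT$ be a large family of hulls. There is an algebra $G$ on $\rho$ such that for every full $G$-closed $Y$ and every $\xi\in Y\cap\lambda$, some $\tau\in\cT$ satisfies $\xi\in\tau$ and $X(\tau)=Y\cap\lambda$.
\end{lemma}

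\begin{proof}
Let $\fA$ be the structure on $\rho$ with a unary predicate for $\lambda^*$ and with a relation $R_{u,k}$ for each $u\in\omega^{<\omega}$ and $k<\omega$. Here $R_{u,k}(i,\zeta,i_1,\zeta_1,\dots,i_k,\zeta_k)$ says that $\nu_i,\nu_{i_1},\dots,\nu_{i_k}$ are measures on one closure point $\alpha$, and that some $\alpha$-code $x$ extending $u$ has $[f_x]_{\nu_i}=\zeta$ and $[N_x]_{\nu_{i_l}}=\zeta_l$ for $1\leq l\leq k$. Let $G$ be given by Lemma~\ref{game} for $\fA$ and the relation ``$\sigma=\sigma_\tau$ for some $\tau\in\cT$''.

Given $Y$ and $\xi$, take a hull $\tau^+$ containing $G$, $Y$ and $\xi$, and put $\sigma=\tau^+\cap Y$. As $\sigma$ is $G$-closed, there is $\tau\in\cT$ such that $e=e_\sigma$ is an isomorphism of $\fA\res\sigma$ onto $\fA\res\sigma_\tau$. If $\zeta\in\tau^+$ and $Y$ is $\zeta$-honest, then by elementarity $\sigma$ is $\zeta$-honest. Thus
\begin{equation}\label{fixed}
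\text{if $\zeta\in\tau^+$ and $Y$ is $\zeta$-honest, then }e(\zeta)=\zeta\in\sigma_\tau.
\end{equation}
By (F1), $e$ is the identity on $\sigma\cap\lambda^*$. Since $e$ respects the predicate for $\lambda^*$,
\begin{equation}\label{low}
\sigma_\tau\cap\lambda^*=\tau^+\cap Y\cap\lambda^*.
\end{equation}
In particular $\xi\in\tau$. By (F2), if $\alpha\in\tau$ is a closure point, then $\tau$ and $\tau^+$ contain the same measures on $\alpha$.

\medskip
\noindent\textit{Claim.} Let $\alpha\in\tau$ be a closure point, let $p<\alpha$, and let $\nu$ be the $\tau^+$-type of $p$. Suppose that $g\in\tau$ and $g^+\in\tau^+$ map $\alpha$ to $\lambda$, and that $[g]_\nu=[g^+]_\nu$. Then $g(p)=g^+(p)\in Y$.
\medskip

Put $\zeta=[g]_\nu$, so that $\zeta\in\sigma_\tau\cap\lambda^*$. Let $x\in\tau$ be an $\alpha$-code for $g$. For each measure $\nu'\in\tau$ on $\alpha$, put $\iota(\nu')=e^{-1}([N_x]_{\nu'})$. The map $e^{-1}$ preserves the relations $R_{x\res m,k}$, and it fixes $\zeta$ and the indices. So $\iota$ witnesses that $x$ is $(\sigma_{\tau^+},\nu,\zeta)$-tame. Proposition~\ref{types} for $\tau^+$ gives
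\[ g(p)\leq g^+(p). \]
This inequality holds for every pair as in the claim. Taking $g^+=0$ and $g$ the characteristic function of $\alpha\setminus B$, for $B\in\nu\cap\tau$, we see that $\nu$ is also the $\tau$-type of $p$.

Return to the given pair. By (\ref{low}), (F2) and elementarity, there is $x^+\in\tau^+$ satisfying (\ref{rep}) for $\nu$ and $\zeta$. Then $g^+(p)=f_{x^+}(p)\in Y$. By (\ref{fixed}), $[N_{x^+}]_{\nu'}\in\sigma_\tau$ for every measure $\nu'\in\tau$ on $\alpha$. So $x^+$ is $(\sigma_\tau,\nu,\zeta)$-tame, and Proposition~\ref{types} for $\tau$ gives $f_{x^+}(p)\leq g(p)$. This proves the claim.

Every element of $X(\tau)$ has the form $g(p)$, where $g:\alpha\to\lambda$ is in $\tau$ and $\alpha$ is a closure point. Let $\nu$ be the $\tau^+$-type of $p$. By (\ref{low}), $[g]_\nu\in\tau^+$, so $\tau^+$ contains some $g^+:\alpha\to\lambda$ representing it. The claim gives $g(p)\in Y$.

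Conversely, choose the witnesses to (F3) in $\tau^+$, and consider an element $g_n(p)$ of $Y\cap\lambda$. Let $\nu$ be the $\tau^+$-type of $p$ on $\alpha_n$. By (\ref{low}), both $\alpha_n$ and $[g_n]_\nu$ are in $\tau$. So $\tau$ contains some $g:\alpha_n\to\lambda$ with $[g]_\nu=[g_n]_\nu$. The claim gives $g_n(p)=g(p)\in X(\tau)$.
\end{proof}

The algebra $G$ just obtained need not be in $M$. Nevertheless, $M$ can bound the part of a $G$-closure that lies below $\lambda^*$. This is our only use of mice in the proof of Theorem~\ref{delta}.

\begin{lemma}\label{local}
Let $G$ be an algebra on $\rho$. There are a function $c:\bR^{<\omega}\to\pw_\kappa(\lambda^*)$ in $M$ and a relation ``$u$ certifies $Y$'', not necessarily in $M$, such that
\begin{enumerate}
\item every small $Y\subseteq\rho$ is certified by some real,
\item if $u_j$ certifies $Y_j$ for each $j\leq k$, then every ordinal below $\lambda^*$ in the $G$-closure of $Y_0\cup\dots\cup Y_k$ belongs to $c(u_0,\dots,u_k)$.
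\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sequence $(\rho_m:m<\omega)$ of nonzero ordinals cofinal in $\rho$. For each term of the algebra $G$ and each $m$, restrict the function given by the term to arguments below $\rho_m$, and replace the values $\geq\rho_m$ by $0$. This gives countably many functions $F$. Every element of the $G$-closure of a set is the value of one of them at a tuple from that set. Each $F$ is in $M$, so there is a single real $z$ such that each is $\OD_z$ in $M$.

We use $\cF_z$ and (H1)--(H4) as computed in $M$. Choose $A_0\subseteq A_1\subseteq\cdots$ such that $\gamma_{A_0,\infty}\geq\lambda^*$ and $\sup_n\gamma_{A_n,\infty}=\rho$. Say that $\cP$ \emph{captures} $\xi$ if, for some $n$, $(\cP,A_n)\in\cF_z$ and $\xi\in I(\cP,A_n)$. By (H2), every $\xi<\rho$ is captured.

The coding lemma gives a map $u\mapsto(K^u_i:i<\beta_u)$ in $M$, where $\beta_u<\kappa$ and each $K^u_i$ is a set of countable premice, with the following property. For any sequence $(K_i:i<\beta)$ in $V$ of nonempty sets of countable premice, with $\beta<\kappa$, there is $u$ such that $\beta_u=\beta$ and $\emptyset\neq K^u_i\subseteq K_i$ for all $i$. Say that $u$ certifies $Y$ if $Y$ has order type $\beta_u$ and each $K^u_i$ is a nonempty set of premice capturing the $i$-th element of $Y$. Clause 1 follows. Fix $u_*$ certifying the countable set of the ordinals $\xi_F$.

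Given $u_0,\dots,u_k$, consider the nonempty finite sequences $\vec K=(K_1,\dots,K_m)$ whose entries have the form $K^u_i$ with $u\in\{u_*,u_0,\dots,u_k\}$. Let $J(\vec K)$ be the intersection of all the sets $I(\cR,A_0)\cap\lambda^*$, where $(\cR,A_0)\in\cF_z$ and $\cR$ is a common iterate of some $\cP_1\in K_1,\dots,\cP_m\in K_m$. If there is no such $\cR$, let $J(\vec K)=\emptyset$. Put
\[ c(u_0,\dots,u_k)=\bigcup_{\vec K}J(\vec K). \]
This is a wellordered union of fewer than $\kappa$ countable sets, so it is small. The definition uses $z$, $u_*$ and $A_0$, but not the sequence of the $A_n$. Hence $c\in M$.

For clause 2, suppose $F(\vec\xi)<\lambda^*$, where $\vec\xi$ is a tuple from $Y_0\cup\dots\cup Y_k$. Let $\vec K$ list the sets that the certificates attach to $\xi_F$ and to the entries of $\vec\xi$. By (H1) and (H3), there is some $\cR$ as in the definition of $J(\vec K)$. Take any such $\cR$, and let $n$ be the largest of the integers witnessing that the corresponding $\cP_1,\dots,\cP_m$ capture their ordinals. By (H1) and (H3), $(\cR,A_n)\in\cF_z$, and $I(\cR,A_n)$ contains $\xi_F$ and all entries of $\vec\xi$. By (H4) and (H3),
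\[ F(\vec\xi)\in I(\cR,A_n)\cap\lambda^*\subseteq I(\cR,A_0). \]
So $F(\vec\xi)\in J(\vec K)$.
\end{proof}

A \emph{covering tree} is a nonempty tree $Q$ on $\bR\times\pw_\kappa(\lambda)$ in which every node, for every $b\in\pw_\kappa(\lambda)$, can be extended by a pair $(t,a)$ with $b\subseteq a$. The \emph{outcome} of a branch $((t_n,a_n):n<\omega)$ is $\bigcup_n a_n$. By $DC$, every covering tree has a branch.

\begin{lemma}\label{tree}
For every algebra $G$ on $\rho$ there is a covering tree $Q\in M$ each of whose outcomes is $Y\cap\lambda$ for some full $G$-closed $Y$.
\end{lemma}

\begin{proof}
Take $c$ and the certificates from Lemma~\ref{local}. Say that a small $Y\subseteq\rho$ \emph{supports} $\xi<\lambda^*$ if the following hold.
\begin{itemize}
\item $Y$ is $\xi$-honest.
\item If $\xi$ is the G\"odel pair of $i<\kappa$ and $\zeta<j_{\nu_i}(\lambda)$, and $\nu_i$ is a measure on $\alpha$, then some $\alpha$-code satisfies (\ref{rep}) for $\nu_i$ and $\zeta$.
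\end{itemize}
This property of $Y$ is closed upwards. By Lemmas~\ref{few} and~\ref{bounds} and ($*$), every $\xi<\lambda^*$ is supported by some $Y$. By ($*$) again, for every small $b\subseteq\lambda^*$ some $Y$ supports all elements of $b$. Call $(b,u)$ \emph{valid} if $b\subseteq\lambda^*$ is small and $u$ certifies such a $Y$.

For every $i<\kappa$ and $\zeta<j_{\nu_i}(\lambda^*)$, there is a valid $(b,u)$ such that $b$ contains the range of a function representing $\zeta$ modulo $\nu_i$. By Lemma~\ref{bounds}, the pairs $(i,\zeta)$ are coded by the ranks of a prewellordering in $M$. The coding lemma therefore gives a set $Z\in M$ of valid pairs that contains such a pair for every $(i,\zeta)$.

We claim that every small subset of $\lambda^*$ is covered by countably many first coordinates of members of $Z$. It suffices to cover $\ran(g)$, where $g:\alpha\to\lambda^*$ and $\alpha$ is a closure point. If this is impossible, the sets $g^{-1}[b]$ with $(b,u)\in Z$ generate a proper countably complete ideal on $\alpha$. By (D4), they are all null for some measure $\nu_i$ on $\alpha$. But a pair $(b,u)\in Z$ provided for $(i,[g]_{\nu_i})$ has $g^{-1}[b]\in\nu_i$. This proves the claim.

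Let $Q$ consist of the finite sequences $((t_n,a_n):n<m)$ of the following kind. Each $t_n$ codes a countable $Z_n\subseteq Z$. Writing $B_n=\bigcup\{b:(b,u)\in Z_n\}$, we require that $0\in B_n$ and $a_n=B_n\cap\lambda$. For $n+1<m$ we also require that $Z_n\subseteq Z_{n+1}$ and that $B_{n+1}$ contain
\begin{enumerate}
\item the G\"odel pairs of elements of $B_n$,
\item the indices of all measures on closure points in $B_n$,
\item the elements of $c(\vec u)$, for each finite sequence $\vec u$ of second coordinates of members of $Z_n$,
\item a closure point $\alpha$ and all the ordinals $[g]_\nu$, for some surjection $g:\alpha\to a_n$ and all measures $\nu$ on $\alpha$.
\end{enumerate}
This definition takes place in $M$. At each step it asks us to cover a small subset of $\lambda^*$, so by the claim $Q$ is a covering tree.

Fix a branch, and put $B=\bigcup_nB_n$. For each of the countably many pairs in $\bigcup_nZ_n$, choose a set witnessing that it is valid. Let $Y$ be the $G$-closure of the union of these sets. Then $Y$ is small and supports every element of $B$. In particular $B\subseteq Y$. Lemma~\ref{local} and clause 3 give $Y\cap\lambda^*=B$, so the outcome of the branch is $Y\cap\lambda$. Now (F1) holds because $Y$ supports the elements of $B$. For the same reason, clauses 1 and 2 give (F2). Clause 4 gives (F3).
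\end{proof}

For $A\subseteq\pw_\kappa(\lambda)$, put $A\in\cU$ if there is an algebra $G$ on $\rho$ such that $Y\cap\lambda\in A$ for every full $G$-closed $Y$. By Lemma~\ref{tree}, $\cU$ is a proper filter.

\begin{proposition}\label{normal}
$\cU$ is a normal fine $\kappa$-complete ultrafilter on $\pw_\kappa(\lambda)$.
\end{proposition}

\begin{proof}
Let $b\in\pw_\kappa(\lambda)$. Lemma~\ref{recognition}, applied to the hulls containing $b$, shows that $\{X:b\subseteq X\}\in\cU$. In particular $\cU$ is fine.

Next let $F:\pw_\kappa(\lambda)\to\lambda$ satisfy $\{X:F(X)\in X\}\in\cU$. For $\xi<\lambda$, let $\cT_\xi$ be the family of hulls $\tau$ with $F(X(\tau))=\xi$, and put $C_\xi=\{\sigma_\tau:\tau\in\cT_\xi\}$. Suppose that no $\cT_\xi$ is large. By the normality of $\mu_\rho$, the family
\[ \cT=\{\tau:\tau\text{ is a hull and }\sigma_\tau\notin C_\xi\text{ for all }\xi\in\tau\cap\lambda\} \]
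is large. Let $G$ be given by Lemma~\ref{recognition} for $\cT$. By Lemma~\ref{tree}, there is a full $G$-closed $Y$ such that $\xi=F(Y\cap\lambda)$ belongs to $Y$. We obtain $\tau\in\cT$ with $\xi\in\tau$ and $X(\tau)=Y\cap\lambda$. Then $\tau\in\cT_\xi$, which contradicts $\tau\in\cT$. So some $\cT_\xi$ is large, and Lemma~\ref{recognition} gives $F^{-1}\{\xi\}\in\cU$.

By the first paragraph, this applies to every function into an ordinal $\beta<\kappa$. Thus every partition of $\pw_\kappa(\lambda)$ into fewer than $\kappa$ pieces has a piece in $\cU$. So $\cU$ is a $\kappa$-complete ultrafilter, and the second paragraph shows that it is normal.
\end{proof}

\section{$\dd$ and $\omega_2$ are ${<}\Theta$-supercompact}

\begin{theorem}\label{delta}
Assume $AD+V=L(\bR)$. Then $\dd$ is ${<}\Theta$-supercompact.
\end{theorem}

\begin{proof}
Otherwise we have $M$, $\kappa$, $\lambda$ and $\cU$ as above. In $M$, let $\cC$ be the set of all $A\subseteq\pw_\kappa(\lambda)$ that contain every outcome of some covering tree. Branches of covering trees are coded by reals, so $M$ contains all of them. By Lemma~\ref{tree}, $\cU\cap M\subseteq\cC$.

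Any two covering trees have a common outcome: use $DC$ to build branches of both with $a_0\subseteq a_0'\subseteq a_1\subseteq a_1'\subseteq\cdots$. So $\cC$ does not contain both a set and its complement. Since $\cU$ is an ultrafilter, $\cC=\cU\cap M$. By Proposition~\ref{normal}, $\cC$ witnesses in $M$ that $\kappa$ is $\lambda$-supercompact. This contradicts the choice of $\lambda$.
\end{proof}

We now release the letters $\kappa$ and $\lambda$. The implication from 2 to 3 below is a short consequence of the Kunen--Martin theorem and may be folklore.

\begin{theorem}\label{main}
Assume $AD+V=L(\bR)$. For an uncountable cardinal $\kappa\leq\dd$, the following are equivalent.
\begin{enumerate}
\item $\kappa$ is $\lambda$-supercompact for every $\lambda<\Theta$.
\item $\kappa$ is $\dd$-strongly compact.
\item $\kappa$ is regular, and is a Suslin cardinal or the successor of a Suslin cardinal.
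\end{enumerate}
\end{theorem}

\begin{proof}
Write $\delta=\dd$. Clearly 1 implies 2.

Assume 3. Since normal measures project, it suffices to consider $\lambda\in[\delta,\Theta)$. By (J) and Theorem~\ref{delta}, there are supercompactness measures $\cU_0$ on $\pw_\kappa(\delta)$ and $\cU_1$ on $\pw_\delta(\lambda)$. For $X\in\pw_\delta(\lambda)$, project $\cU_0$ to $\pw_\kappa(\mathrm{ot}(X))$, and transfer the result along the increasing enumeration of $X$. This gives a normal fine $\kappa$-complete ultrafilter $\cU_X$ on $\pw_\kappa(X)$. Put
\[ A\in\cU_2\iff\{X:A\cap\pw_\kappa(X)\in\cU_X\}\in\cU_1. \]
Then $\cU_2$ is a fine $\kappa$-complete ultrafilter on $\pw_\kappa(\lambda)$. For $\cU_1$-almost every $X$, a given choice function is constant $\cU_X$-almost everywhere, with a value $\xi_X\in X$. The map $X\mapsto\xi_X$ is constant $\cU_1$-almost everywhere. So $\cU_2$ is normal, and 1 holds.

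Assume 2, and fix a fine $\kappa$-complete ultrafilter on $\pw_\kappa(\delta)$. If $\kappa$ were singular, almost every $X$ would contain $\kappa$ as a subset. So $\kappa$ is regular. Let $\beta$ be the supremum of the Suslin cardinals below $\kappa$. By (D2), $\beta$ is a Suslin cardinal, so it suffices to rule out $\beta^+<\kappa$.

Suppose $\beta^+<\kappa$. Let $\prec$ be the strict part of a $\DD$ prewellordering of length greater than $\beta^+$. Write ${\prec}=p[T]$, where $T$ is a tree on $\omega\times\omega\times\delta$, and put ${\prec_X}=p[T\res X]$. We show by induction on $\xi<\kappa$ that if $u$ has $\prec$-rank at least $\xi$, then it has $\prec_X$-rank at least $\xi$ for almost every $X$.

Let $\zeta<\xi$, and take $v\prec u$ of rank at least $\zeta$. By fineness and countable completeness, $v\prec_Xu$ for almost every $X$. By induction, the $\prec_X$-rank of $u$ exceeds $\zeta$ for almost every $X$. Intersecting over $\zeta<\xi$ completes the induction.

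Hence some $\prec_X$ has length at least $\beta^+$. But $\prec_X$ is $|X|$-Suslin and $|X|<\kappa$, so it is $\beta$-Suslin. This contradicts the Kunen--Martin theorem.
\end{proof}

The odd projective ordinals are Suslin cardinals, the even ones are their successors, and all of them are regular (see \cite{JacksonHandbook}). So we have the following.

\begin{corollary}
Assume $AD+V=L(\bR)$. Then $\omega_2$, and more generally every $\boldsymbol{\delta}^1_n$, is ${<}\Theta$-supercompact.
\end{corollary}

\section{Iteration sets and a question}

Let $A$ be ordinal definable and let $\lambda\leq\gamma_{A,\infty}$. Following \cite{Sargsyan}, call $X\subseteq\lambda$ an \emph{$A$-iteration set} if it is a union of sets of the form $I(\cP,A)\cap\lambda$. Sargsyan conjectured that such sets are cofinal in $\pw_\kappa(\lambda)$ whenever $\kappa$ is a Suslin cardinal or the successor of one, and he verified this for $\omega_1$ and $\omega_2$.

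\begin{corollary}
Let $\kappa$ satisfy the conditions of Theorem~\ref{main}, and let $\kappa\leq\lambda<\Theta$ with $\lambda\leq\gamma_{A,\infty}$. Then some normal fine $\kappa$-complete ultrafilter on $\pw_\kappa(\lambda)$ concentrates on $A$-iteration sets. In particular, these sets are cofinal in $\pw_\kappa(\lambda)$.
\end{corollary}

\begin{proof}
Take any ultrafilter given by Theorem~\ref{main}. For each $\xi<\lambda$, by (H2), almost every $X$ includes some countable set $I(\cP,A)\cap\lambda$ that contains $\xi$. The diagonal intersection of these measure one sets consists of $A$-iteration sets. Finally, almost every $X$ includes any given member of $\pw_\kappa(\lambda)$.
\end{proof}

This corollary says nothing about singular Suslin cardinals. Our arguments also do not reach cardinals above $\dd$, because Lemma~\ref{few} and the choice of $\lambda^*$ require the measures $\nu_i$ to live on ordinals below the largest Suslin cardinal of $M$.

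\begin{question}
Assume $AD+V=L(\bR)$. Is $(\dd)^+$ ${<}\Theta$-supercompact? Is any cardinal strictly between $(\dd)^+$ and $\Theta$ ${<}\Theta$-strongly compact?
\end{question}

\end{document}
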